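# Closed geodesics on manifolds with locally convex ends

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chambers, Liokumovich, Nabutovsky and Rotman conjectured that every complete non-compact Riemannian manifold with locally convex ends has a closed geodesic. We prove this in dimension three. In every dimension, and for any number of ends, we prove it for all non-aspherical manifolds and for all manifolds with a cusp. One restricted aspherical case remains open in dimensions at least four. We also show that the relativistic N-centre problem with Coulomb forces, N ≥ 2, has infinitely many periodic orbits at every non-negative energy, in every dimension.

## 1. Introduction

Throughout, $M$ is a connected complete Riemannian manifold of dimension $n\ge2$, and closed geodesics are non-constant.

Suppose that finitely many disjoint closed connected piecewise smooth hypersurfaces $\Sigma_i$ cut $M$ into a compact core $K$ and non-compact closed pieces $E_i$, with $\partial E_i=\Sigma_i$. Following [CLNR], $M$ has *locally convex ends* if every sufficiently short minimizing geodesic with endpoints on $\Sigma_i$ lies in $E_i$.

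**Conjecture [CLNR].** Every manifold with locally convex ends has a closed geodesic.

Every non-compact complete surface of finite area has such ends. This is the first step in Bangert's proof that these surfaces have closed geodesics [Ba]. His question whether finite volume suffices when $n\ge3$ is open.

### Previous results

- The conjecture holds for $n=2$, by Thorbergsson [Th] and Bangert [Ba].
- In every dimension there is a stationary geodesic net with one vertex [CLNR]. Beach [Be] recently bounded its length when the volume is finite.
- The strongest result for $n\ge3$ is due to Dey [D]. He proves the conjecture for **one** end, provided that the image of $\pi_1E_1\to\pi_1M$ is the whole group or its conjugates do not cover the group. He also shows that a one-ended counterexample must have the same spaces of non-contractible loops as its end, up to weak equivalence.
- Other existence theorems prescribe the geometry at infinity. Those of [BG, AM] exclude close conjugate points there and need loop space homology in high degree. Tanaka [Ta] treats metrics on $\mathbb R\times S^{n-1}$ asymptotic to the round cylinder.

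These results do not cover, for example, general metrics with two locally convex ends on $\mathbb R\times S^2$.

### New results

Call $E_i$ a *cusp* if, for every $\varepsilon>0$, the inclusion $\Sigma_i\to E_i$ is homotopic to a map that multiplies lengths of curves by at most $\varepsilon$. An example is $\Sigma_i\times[0,\infty)$ with a metric $dt^2+\sigma_t$, where $\sigma_t\to0$ uniformly.

**Theorem A.** *A manifold $M$ with locally convex ends has a closed geodesic in each of the following cases:*

1. *$n=3$;*
2. *$M$, or one of its ends, is not aspherical;*
3. *at least one end is a cusp;*
4. *$\pi_1M$ is virtually solvable (for example finite), or some $\pi_1\Sigma_i$ is finite.*

Case 3 answers Bangert's question for manifolds whose ends are warped products $dt^2+f_i(t)^2\sigma_i$ over closed manifolds, whatever the compact core. Indeed, finite volume forces $\inf f_i=0$, and cutting where $f_i'<0$ gives locally convex cusps.

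Theorem A rests on a structure theorem that needs no boundary regularity. Call a closed set $E\subset M$ *locally convex* if there is a continuous function $\delta$ on $M$, with $0<\delta<\operatorname{inj}$, such that $E$ contains the minimizing geodesic between any $p,q\in E$ with $d(p,q)<\delta(p)$.

The union of locally convex ends is such a set. A short geodesic between two of its points that left it would contain an arc through the interior of $K$ with both endpoints on the same $\Sigma_i$.

**Theorem B.** *Let $E\ne\emptyset$ be closed and locally convex, with $U=M\setminus E$ non-empty and bounded. Let $X$ be the universal cover of $M$, let $\Gamma$ be its deck group, and let $\mathcal B$ be the set of components of the preimage of $E$. If no closed geodesic meets $\overline U$, then:*

- *(i) $X$ and all $B\in\mathcal B$ are weakly contractible;*
- *(ii) every $g\in\Gamma\setminus\{1\}$ preserves exactly one $B\in\mathcal B$;*
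- *(iii) no $B\in\mathcal B$ is preserved by all of $\Gamma$.*

**What is not proved.** We do not settle the whole conjecture for $n\ge4$. A counterexample would have to be aspherical, with aspherical ends and no cusp. Its fundamental group would be the union of the conjugates of the end groups, which would be malnormal and of infinite index. I do not know whether any manifold has this topology.

Our last result concerns the relativistic $N$-centre problem

$$\frac{d}{dt}\frac{m\dot x}{\sqrt{1-|\dot x|^2/c^2}}=\nabla V(x),\qquad V(x)=\sum_{i=1}^N\frac{\alpha_i}{|x-\xi_i|},\tag{1}$$

with $\alpha_i>0$ and distinct $\xi_i\in\mathbb R^n$. The energy is $h=mc^2\big((1-|\dot x|^2/c^2)^{-1/2}-1\big)-V(x)$.

In [BDM], periodic orbits of each energy $h>0$ are found in the plane for singularities stronger than Coulomb's, and the Coulomb case is left open. One centre at negative energy is treated in [BFP], and two centres in [BC].

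**Theorem C.** *For $n\ge2$, $N\ge2$ and $h\ge0$, equation (1) has infinitely many geometrically distinct collision-free periodic orbits of energy $h$.*

For centres in a common plane this follows by minimization (compare [BK]). The new case is that of non-coplanar centres.

### Method

The proof of Theorem C uses, and that of Theorem B resembles, the scheme of Boscaggin, Feltrin and Papini [BFP], which they trace to Tanaka:

1. Penalize the functional to restore compactness.
2. Show that the critical loops lost in the limit lie entirely in the singularity.
3. Show that those loops cannot account for the topology of the variational problem.

The two settings are directly related: for the Jacobi metric, a relativistic Coulomb centre is a locally convex end (§5).

In [BFP] the lost loops are round circles, excluded by their level and Morse index. A general end has no limit model, so we use only the fact that each lost loop lies in a *single* end. In the universal cover, this forces cup products between different ends to vanish. Hopf's classical argument for H-spaces shows that they cannot.

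Our penalty term is that of Benci and Giannoni [BG]. Shortening loops relative to convex ends goes back to [Ba, CLNR, D].

## 2. Penalization

In §§2–3 we assume the hypotheses of Theorem B. Let $\Lambda Y$ be the space of continuous loops $\mathbb R/\mathbb Z\to Y$, and identify $Y$ with the constant loops. Put

$$Z=\Lambda E\cup M\subset\Lambda M.$$

By local convexity, $E$ is locally contractible, and uniformly close loops in $E$ are homotopic in $E$.

**Proposition 2.1.** *Every map $f:(D^q,\partial D^q)\to(\Lambda M,Z)$, $q\ge0$, is homotopic as a map of pairs to a map into $Z$. Thus $Z\hookrightarrow\Lambda M$ is a weak homotopy equivalence.*

*Proof.* Every deformation below keeps loops in $E$ inside $E$ and keeps the constant loops of the family constant.

**Step 1: polygons.** For large $k_0$, deform each $f(y)$ pointwise along short geodesics to the geodesic polygon with vertices $f(y)(j/k_0)$. The resulting loops are all $L$-Lipschitz for some $L>0$.

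**Step 2: the penalized energy.** Choose a compact set $Q$ containing these loops and the closed $L$-neighbourhood of $\overline U$. Choose a smooth proper function $\phi:M\to[0,\infty)$ that vanishes on $Q$. Let $\rho>0$ be the minimum of $\delta$ on the closed $L$-neighbourhood of $\{\phi\le L^2\}$.

Take a multiple $k\ge3$ of $k_0$ with $L/\sqrt k<\rho$. On $M^k$ define

$$F(x)=k\sum_{j\in\mathbb Z/k}d(x_j,x_{j+1})^2+\phi(x_0),\qquad P=\{F\le L^2\}.$$

On $P$ we have $\sum_j d(x_j,x_{j+1})\le\sqrt{F(x)}\le L$ and $d(x_j,x_{j+1})<\rho$. Hence $P$ is compact, $F$ is smooth near $P$, and each $x\in P$ determines a polygon $\gamma_x$ continuously. Our family consists of such polygons.

The negative gradient flow $\psi_t$ of $F$ is defined on $P$ for all $t\ge0$. It is given by

$$\dot x_j=2k\exp_{x_j}^{-1}x_{j-1}+2k\exp_{x_j}^{-1}x_{j+1},$$

with the extra term $-\nabla\phi(x_0)$ when $j=0$. It fixes the constant loops in $Q$.

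The flow also preserves $P\cap E^k$. The flow of each displayed term slides one vertex towards a neighbour along a short geodesic, so it preserves $E^k$ in forward time. The flow of $-\nabla\phi$ fixes $U$ pointwise, so it preserves $E$. Since $E^k$ is closed, the Lie–Trotter product formula gives the claim for the sum of these fields.

**Step 3: locating the critical points.** Consider the relatively open set

$$O=\{x\in P:\ x_j\notin\overline U\text{ for all }j\}\cup\{x\in P:F(x)<\rho^2/2\}.$$

Every critical point $x\in P$ lies in $O$:

- If $\phi(x_0)>0$, then $d(x_0,\overline U)>L$, so $\gamma_x$ misses $\overline U$.
- If $\phi(x_0)=0$, then $\nabla\phi(x_0)=0$. So $\gamma_x$ is constant, or it is a closed geodesic and misses $\overline U$ by hypothesis.

Every trajectory therefore enters $O$. The set $O$ lies in the forward invariant set $P'=P\cap(E^k\cup\{F<\rho^2/2\})$. By compactness, $\psi_T(P)\subset P'$ for some $T$. Deform the family by the flow up to time $T$.

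**Step 4: short loops.** Let $\chi:\mathbb R\to[0,1]$ be continuous, equal to $1$ below $\rho^2/2$ and to $0$ above $3\rho^2/4$. To the loops with $F(x)<\rho^2$ apply the homotopy

$$\gamma_x\longmapsto\exp_{x_0}\!\big((1-s\chi(F(x)))\exp_{x_0}^{-1}\gamma_x\big),\qquad 0\le s\le1,$$

and leave the others fixed. At $s=1$ every loop is constant or lies in $E$. ∎

## 3. Proof of Theorem B

The first lemma is the group-theoretic form of Dey's condition [D].

**Lemma 3.1.** *Every $B\in\mathcal B$ is simply connected, and (ii) holds.*

*Proof.* Write $E_i$ for the components of $E$. One path component of $Z$ consists of $M$ and the loops contractible in $E$. The others are the non-trivial free homotopy classes of the $E_i$.

By Proposition 2.1, $\pi_0Z\to\pi_0\Lambda M$ is bijective. So each $\pi_1E_i$ injects into $\Gamma$, which proves the first assertion. Let $\Gamma_i$ be its image. The same bijection shows that each non-trivial conjugacy class of $\Gamma$ meets exactly one $\Gamma_i$, and does so in a single $\Gamma_i$-conjugacy class.

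For any space $Y$, the image of the evaluation map $\pi_1(\Lambda Y,\gamma)\to\pi_1Y$ is the centralizer of $[\gamma]$. Surjectivity on $\pi_1$ in Proposition 2.1 thus gives $C_\Gamma(a)\subset\Gamma_i$ for every $a\in\Gamma_i\setminus\{1\}$.

As a $\Gamma$-set, $\mathcal B=\bigsqcup_i\Gamma/\Gamma_i$, so every element has a fixed point. Suppose that $a\in\Gamma_i\setminus\{1\}$ fixes $g\Gamma_j$. Then $g^{-1}ag\in\Gamma_j$, so $j=i$ and $g^{-1}ag=b^{-1}ab$ for some $b\in\Gamma_i$. Hence $gb^{-1}\in C_\Gamma(a)\subset\Gamma_i$, and $g\Gamma_j=\Gamma_i$. ∎

From now on, homology has coefficients in a field.

**Lemma 3.2.** *The inclusions induce an isomorphism*

$$\bigoplus_{B\in\mathcal B}H_*(\Lambda B,B)\;\cong\;H_*(\Lambda X,X).\tag{2}$$

*Proof.* Let $\tilde E\subset X$ be the preimage of $E$, and put $\tilde Z=\Lambda\tilde E\cup X$. A loop in $X$ lies in $\tilde Z$ exactly when its projection lies in $Z$. Lifting the homotopies of Proposition 2.1 shows that $\tilde Z\hookrightarrow\Lambda X$ is a weak equivalence.

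Let $\mathcal S$ be the open set of loops with $\max_t d(\gamma(0),\gamma(t))<\delta(\gamma(0))$, where $\delta$ is lifted to $X$. Radial contraction deformation retracts $\mathcal S\cap\tilde Z$ onto $X$, and $\mathcal S\cap\Lambda\tilde E$ onto $\tilde E$. Excising the constant loops gives $H_*(\Lambda\tilde E,\tilde E)\cong H_*(\tilde Z,X)$. Finally, $\Lambda\tilde E=\bigsqcup_B\Lambda B$. ∎

**Lemma 3.3.** *Let $Y$ be simply connected, with based loop space $\Omega Y$.*

*(a) If $Y$ is acyclic, then $H_*(\Lambda Y,Y)=0$. Otherwise there is a least $p\ge1$ with $H_p(\Omega Y)\neq0$, and $H_p(\Omega Y)\to H_p(\Lambda Y,Y)$ is an isomorphism.*

*(b) If $A\subset Y$ is simply connected and $H_*(\Lambda A,A)\to H_*(\Lambda Y,Y)$ is an isomorphism, then $H_*(Y,A)=0$.*

*Proof.* (a) The path fibration shows that $Y$ is acyclic exactly when $\Omega Y$ is. Both claims then follow from the Serre spectral sequence

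$$H_s(Y)\otimes\tilde H_t(\Omega Y)\Rightarrow H_{s+t}(\Lambda Y,Y).$$

(b) Suppose not, and let $l\ge2$ be the first degree with $H_l(Y,A)\ne0$. Let $T$ be the homotopy fibre of $A\to Y$. The spectral sequence

$$H_s(Y)\otimes\tilde H_{t-1}(T)\Rightarrow H_{s+t}(Y,A)$$

shows that $\tilde H_*(T)$ is first non-zero in degree $l-1$.

The fibration $\Omega A\to\Omega Y\to T$ is pulled back from the path fibration of $A$, so its local coefficients are trivial. Let $\Lambda_AY$ be the space of loops in $Y$ that start in $A$. The spectral sequences

$$\tilde H_s(T)\otimes H_t(\Omega A)\Rightarrow H_{s+t}(\Omega Y,\Omega A),$$
$$H_s(A)\otimes H_t(\Omega Y,\Omega A)\Rightarrow H_{s+t}(\Lambda_AY,\Lambda A)$$

show in turn that their limits are first non-zero in degree $l-1$. In particular,

$$H_{l-1}(\Lambda_AY,\Lambda A)\ne0.\tag{3}$$

Now consider the spectral sequence of $(\Lambda Y,\Lambda_AY)$ over $(Y,A)$. The constant loops split off its bottom row. The remaining terms $H_s(Y,A)\otimes\tilde H_t(\Omega Y)$ vanish for $s+t\le l$. Therefore $H_j(\Lambda_AY,A)\to H_j(\Lambda Y,Y)$ is an isomorphism for $j\le l-1$.

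By the hypothesis, $H_j(\Lambda A,A)\to H_j(\Lambda_AY,A)$ is then also an isomorphism for $j\le l-1$. The exact sequence of the triple $(\Lambda_AY,\Lambda A,A)$ contradicts (3). ∎

The next lemma is the key step.

**Lemma 3.4.** *Over any field, at most one $B\in\mathcal B$ is not acyclic.*

*Proof.* Suppose that $B_1\ne B_2$ are not acyclic. Choose non-zero classes $a_i\in H_{p_i}(\Omega B_i)$ of least positive degree. They are primitive: the diagonal sends $a_i$ to $a_i\otimes1+1\otimes a_i$.

By Lemma 3.3(a) and (2), there is $u_i\in H^{p_i}(\Lambda X,X)$ that takes the value $1$ on $a_i$ and restricts to zero on $(\Lambda B,B)$ for every $B\ne B_i$. The product $u_1\smile u_2$ restricts to zero on every $(\Lambda B,B)$. By (2),

$$u_1\smile u_2=0.$$

Join the base points of $B_1$ and $B_2$ by a path $\tau$. Define

$$\mu:\Omega B_1\times\Omega B_2\to\Lambda X,\qquad \mu(\gamma_1,\gamma_2)=\gamma_1*\tau*\gamma_2*\tau^{-1}.$$

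On each factor, $\mu$ is homotopic to the inclusion. Regarding the $u_i$ as absolute classes, primitivity gives

$$\langle\mu^*(u_1\smile u_2),a_1\times a_2\rangle
=\pm\langle u_1,a_1\rangle\langle u_2,a_2\rangle\pm\langle u_1,a_2\rangle\langle u_2,a_1\rangle=\pm1.$$

This is a contradiction. ∎

**Proof of (iii).** Use $\mathbb F_2$ coefficients, and suppose that $\Gamma$ preserves $B_0\in\mathcal B$.

If $\Gamma=1$, Lemma 3.4 lets us choose $B_0$ so that all other $B$ are acyclic. If $\Gamma\ne1$, then (ii) shows that every other $B$ has trivial stabilizer. Such a $B$ has a distinct homeomorphic translate, so it is acyclic by Lemma 3.4. In both cases, all $B\neq B_0$ are acyclic, and so are all components of $E$ other than $E_0=B_0/\Gamma$.

By (2) and Lemma 3.3, $H_*(X,B_0)=0$. The chain complex of $(X,B_0)$ is thus an acyclic, bounded below complex of free $\mathbb F_2\Gamma$-modules, and hence contractible. It follows that $H_*(M,E_0)=0$. Since $n\ge2$,

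$$H_n(M,E)\cong H_{n-1}(E,E_0)=0.$$

On the other hand, $\overline U$ is compact, so there is a fundamental class in $H_n(M,M\setminus\overline U)$. For $x\in U$, its image in $H_n(M,M\setminus\{x\})$ is non-zero. This map factors through $H_n(M,E)$, a contradiction.

**Proof of (i).** By (iii), every $B$ has a distinct homeomorphic translate. By Lemma 3.4, every $B$ is therefore acyclic over every field. By (2) and Lemma 3.3(a), so is $X$. These spaces are then acyclic over $\mathbb Z$. Being simply connected, they are weakly contractible. ∎

## 4. Proof of Theorem A

Suppose that $M$ has locally convex ends and no closed geodesic. Theorem B applies to $E=\bigcup E_i$, and (i) excludes **case 2**.

By (iii), $\Gamma\ne1$. Since $M$ is aspherical and finite-dimensional, $\Gamma$ is torsion-free. By (ii), each $\Gamma_i=\pi_1E_i$ is *malnormal*: $\Gamma_i\cap g\Gamma_ig^{-1}=1$ for $g\notin\Gamma_i$.

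**Lemma 4.1.** *Each $\Gamma_i$ is infinite and has infinite index, and $\pi_1\Sigma_i\to\Gamma_i$ is onto.*

*Proof.* Since $E_i$ is connected and non-compact, $H_n(E_i,\Sigma_i;\mathbb F_2)=0$. So $[\Sigma_i]\neq0$ in $H_{n-1}(E_i;\mathbb F_2)$. As $E_i$ is aspherical, $\Gamma_i$ is non-trivial, hence infinite.

By (iii), $\Gamma_i\neq\Gamma$. If the index were finite, some non-trivial element would fix every point of $\Gamma/\Gamma_i$, contradicting (ii).

Let $A$ and $C$ be the images in $\Gamma$ of $\pi_1(M\setminus\operatorname{int}E_i)$ and $\pi_1\Sigma_i$. Van Kampen's theorem gives $\Gamma=A*_C\Gamma_i$. The other end groups are conjugate into $A$, so by (ii) every element is conjugate into a factor.

If $C$ were proper in both factors, take $a\in A\setminus C$ and $b\in\Gamma_i\setminus C$. The cyclically reduced element $ab$ would be conjugate into neither factor. Also $C=A$ would give $\Gamma=\Gamma_i$. Hence $C=\Gamma_i$. ∎

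### Case 4

By Lemma 4.1, each $\pi_1\Sigma_i$ is infinite.

If the infinite group $\Gamma$ were virtually solvable, it would have a non-trivial abelian normal subgroup. By (ii), the non-trivial elements of that subgroup would all have the same unique fixed point in $\mathcal B$. By normality, $\Gamma$ would fix it too, contradicting (iii). ∎

### Case 1: dimension three

We first show that $\pi_1\Sigma_i\to\pi_1E_i$ is injective. Otherwise the loop theorem gives a properly embedded disc $\Delta\subset E_i$ whose boundary is essential in $\Sigma_i$. There is then a non-trivial free homotopy class in $E_i$ all of whose loops meet $\Delta$:

- If $\Delta$ does not separate $E_i$, take the class of a loop crossing it once.
- If $\Delta$ cuts $E_i$ into $W_1$ and $W_2$, neither closed surface $\partial W_j$ is a sphere. The kernel of $H_1(\partial W_j;\mathbb F_2)\to H_1(W_j;\mathbb F_2)$ is isotropic for the intersection form, so $\pi_1W_j\ne1$. Take an element of $\pi_1W_1*\pi_1W_2$ that is conjugate into neither factor.

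A length-minimizing sequence in this class stays in a compact set. By Arzelà–Ascoli, the class contains a shortest loop. Local convexity lets us replace its short subarcs by minimizing segments within the class, so it is a closed geodesic of $M$. This contradiction proves injectivity.

Together with Lemma 4.1, this gives $\pi_1\Sigma_i\cong\pi_1E_i$ for all $i$, and so $\pi_1K\cong\Gamma$. By (ii), every loop in $K$ is freely homotopic in $K$ into $\partial K$. The same holds in the orientable cover of $K$ of degree one or two.

We apply to that cover the theorem of Brin, Johannson and Scott [BJS]:

> If every loop in a compact orientable 3-manifold is freely homotopic into the boundary, then the fundamental group of some boundary component surjects onto that of the manifold.

It follows that some $\Gamma_i$ has index at most two, contradicting Lemma 4.1. ∎

### Case 3: cusps

Fix an end $E_i$ and a lift $B\in\mathcal B$ with stabilizer $G=\Gamma_i$. Its boundary $S$ is connected by Lemma 4.1, and $G$ acts on $S$ cocompactly.

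Let $d_S$ and $d_B$ be the intrinsic length metrics of $S$ and $B$, and let $d$ be the distance in $X$. By local convexity, $d_B=d$ locally, and shortest paths in $B$ are geodesics of $X$.

**Proposition 4.2.** *There is a constant $C$ such that $d_S(x,y)\le C\,(d_B(x,y)+1)$ for all $x,y\in S$.*

*Proof.* Choose a compact set $D\subset S$ with $GD=S$, and an element $v\in\Gamma\setminus G$. Put $W=\operatorname{diam}(D\cup vD)$. For $x\in aD$ and $y\in bD$ with $a,b\in G$, the element $g=bva^{-1}$ satisfies

$$g\notin G,\qquad d(y,gx)\le W.\tag{4}$$

For $g\notin G$ define

$$\mathcal C_g=\{(x,y)\in S\times S: d(y,gx)\le W+1\},\qquad \ell_g(x,y)=d_B(x,y)+d(y,gx).$$

**Claim 1.** *There is $C>0$, independent of $g$, such that any two points $(x,y),(x',y')\in\mathcal C_g$ satisfy $d_S(x,x')+d_S(y,y')\le C$. In particular, $\mathcal C_g$ is compact.*

The set $\mathcal F=\{u\in\Gamma\setminus G: d(D,uD)\le W+1\}$ is finite. Write $x\in aD$, $y\in bD$, $x'\in a'D$ and $y'\in b'D$, with $a,b,a',b'\in G$. Then $u=b^{-1}ga$ and $u'=b'^{-1}ga'$ lie in $\mathcal F$, and

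$$u'=(b^{-1}b')^{-1}\,u\,(a^{-1}a').$$

By malnormality, the map $(s,t)\mapsto t^{-1}us$ is injective on $G\times G$. So $(u,u')$ determines $(a^{-1}a',b^{-1}b')$, which therefore lies in a finite set independent of $g$. This proves Claim 1.

**Claim 2.** *If $(x,y)$ minimizes $\ell_g$ on $\mathcal C_g$ and $x\neq y$, then $d(y,gx)=W+1$.*

Suppose that $d(y,gx)<W+1$. Let $\alpha$ be a shortest path in $B$ from $x$ to $y$, and $\beta$ a shortest path in $X$ from $y$ to $gx$. Both are non-constant geodesics, since $x\ne y$ and $gB\cap B=\emptyset$.

Suppose that $\alpha*\beta$ has a corner at $y$. Cut the corner by a short segment starting at a point $z$ of $\alpha$ close to $y$. The new path from $x$ to $gx$ is shorter, and its part after $z$ has length less than $W+1$.

That part starts in $B$ and ends outside $B$. Let $y'$ be its first point on $S$. Up to $y'$, the new path lies in $B$. Hence $(x,y')\in\mathcal C_g$ and $\ell_g(x,y')<\ell_g(x,y)$, which is impossible.

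The same argument, run backwards with $gB$ in place of $B$, shows that $\beta*g\alpha$ has no corner at $gx$. So $\alpha*\beta$ projects to a closed geodesic of $M$. This contradiction proves Claim 2.

Now start from any $(x_0,y_0)\in S\times S$. Given $(x_j,y_j)$ with $x_j\ne y_j$, choose $g$ for this pair as in (4), and let $(x_{j+1},y_{j+1})$ minimize $\ell_g$ on $\mathcal C_g$. By Claim 2, either $x_{j+1}=y_{j+1}$ or

$$d_B(x_{j+1},y_{j+1})+W+1\le d_B(x_j,y_j)+W.$$

The two points therefore coincide after at most $d_B(x_0,y_0)+1$ steps. By Claim 1, each step changes $d_S(x_j,y_j)$ by at most $C$. ∎

Suppose now that $E_i$ is a cusp. Lifting the homotopy in the definition gives a $G$-equivariant map $f:S\to B$ with $d_B(fx,fy)\le\varepsilon\,d_S(x,y)$. By cocompactness, $d_B(x,fx)$ is bounded. Thus

$$d_B(x,y)\le C_\varepsilon+\varepsilon\,d_S(x,y)\qquad(x,y\in S).$$

Taking $\varepsilon=1/(2C)$ and applying Proposition 4.2 shows that $S$ is bounded. This is impossible, because the infinite group $G$ acts properly on $S$. Theorem A is proved. ∎

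## 5. Proof of Theorem C

Here the lost loops are circles, as in [BFP], and we control them by their Morse index.

Put $\Phi=(V+h)(V+h+2mc^2)>0$. By the relativistic Maupertuis principle [BDM, Proposition 2.1], closed geodesics of the metric $J=\Phi\,|dx|^2$ on $\mathbb R^n\setminus\{\xi_1,\dots,\xi_N\}$ reparametrize to periodic solutions of (1) with energy $h$.

**Convexity.** Geodesics of any conformal metric $\Phi|dx|^2$ can be parametrized so that $x''=\frac12\nabla\Phi$ and $|x'|^2=\Phi$. The Euclidean distance $r$ to a fixed point then satisfies

$$(r^2)''=r^{-1}\partial_r(r^2\Phi).\tag{5}$$

For $r=|x|$ large, the right side is positive. Indeed, $r\partial_r\Phi/\Phi$ tends to $0$ if $h>0$ and to $-1$ if $h=0$. So a large ball $\{|x|\le R\}$ has strictly convex boundary.

For $r=|x-\xi_i|$, write $V=\alpha_i/r+V_i$ and $\Psi=r^2\Phi$. Then $\Psi\ge\alpha_i^2$, and as $r\to0$,

$$\partial_r\Psi\to2\alpha_i\big(V_i(\xi_i)+h+mc^2\big)>0.$$

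Fix a small $r_0$ such that $\partial_r\Psi>0$ on each punctured ball $\{0<r\le r_0\}$. By (5), these balls are locally convex ends.

**Penalization.** For $0<4\varepsilon<r_0$, replace $\Psi$ near each centre by

$$\Psi_\varepsilon=\chi\Psi+(1-\chi)\psi,\qquad \psi(r)=\frac{\alpha_i^2}{5}\Big(\frac r\varepsilon+\frac\varepsilon r\Big).$$

Here $\chi(r)$ is smooth and non-decreasing, equal to $0$ for $r\le2\varepsilon$ and to $1$ for $r\ge4\varepsilon$. Since $\psi\le\Psi$ on $[2\varepsilon,4\varepsilon]$, the derivative $\partial_r\Psi_\varepsilon$ has the sign of $r-\varepsilon$ on $(0,r_0]$.

Call the new metric $J_\varepsilon$. For this metric, the compact domain

$$M_\varepsilon=\{|x|\le R,\ |x-\xi_i|\ge\varepsilon/2\text{ for all }i\}$$

has strictly convex boundary. It deformation retracts onto the fixed domain $M_*$ defined with $r_0$ in place of $\varepsilon/2$.

Given $L$, choose $\varepsilon$ so small that $\alpha_i\log(r_0/4\varepsilon)>L$ for all $i$. A closed $J_\varepsilon$-geodesic in $M_\varepsilon$ of length at most $L$ is then of one of two kinds.

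- It meets $M_*$. Then it cannot reach the modified region, so it is a closed $J$-geodesic.
- It lies in one of the balls $\{r<r_0\}$. Applying (5) at the maximum and minimum of $r$ gives $r\equiv\varepsilon$. So it is a $k$-fold great circle of that round sphere.

**The case $n=2$.** Let $a_i$ be the standard generators of $\pi_1M_*$. For each $k\ge1$, minimize length in the class $a_1a_2^k$ in $M_\varepsilon$, with $\varepsilon$ small. The minimizer is of the first kind. The homology classes of these minimizers are primitive and distinct up to sign, so they give infinitely many orbits.

**The case $n\ge3$.** Near $r=\varepsilon$, with $s=\log(r/\varepsilon)$, the metric is

$$J_\varepsilon=\tfrac25\alpha_i^2\cosh s\,(ds^2+d\theta^2).$$

The sphere $\{s=0\}$ is totally geodesic, and the second variation normal to it is positive definite. Its $k$-fold great circles therefore form a non-degenerate critical manifold of index $(2k-1)(n-2)$. This manifold is the unit tangent bundle of $S^{n-1}$, of dimension $2n-3$. For each centre, at most two values of $k$ can thus contribute to a given homology degree. The total contribution of all these circles is bounded independently of the degree, $L$ and $\varepsilon$.

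Suppose that $J$ has only finitely many geometrically distinct closed geodesics. By Gromoll and Meyer [GM] (see also [AM, §3.2]), the local homology of all their iterates has total dimension in degree $j$ bounded independently of $j>n$.

Fix $j>n$. Represent a basis of $H_j(\Lambda M_*;\mathbb F_2)$ by cycles of loops with energy less than $L^2$, and choose $\varepsilon$ for this $L$. These classes remain independent in $\Lambda M_\varepsilon$.

The polygon flow of §2, with $\phi=0$, preserves the compact convex domain $M_\varepsilon$, and closed geodesics avoid its boundary. So the Morse inequalities hold as on a closed manifold. Applied below level $L^2$, they bound $\dim H_j(\Lambda M_*;\mathbb F_2)$ by a constant independent of $j$.

However, $M_*$ is homotopy equivalent to a wedge of $N\ge2$ spheres $S^{n-1}$. By Vigué-Poirrier and Sullivan [VS], if the rational cohomology ring of a simply connected finite complex needs at least two generators, its free loop space has unbounded rational Betti numbers. The $\mathbb F_2$ Betti numbers are at least as large. This contradiction proves Theorem C. ∎
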